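\documentclass[11pt]{amsart}
\usepackage{enumerate}
\usepackage{amssymb, amsmath}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\HH{{\mathcal H}}
\def\GL{{\rm GL}}
\def\Res{{\rm Res}}
\def\disc{{\rm disc}}
\def\hgt{{\rm ht}}
\def\bx{{\mathbf x}}
\def\by{{\mathbf y}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\title[Integral points of low degree on Thue curves]{Almost all Thue equations of degree $n$ have \\ no integral points of degree less than $n-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq 3$ and let $h$ be a nonzero integer. We show that for $100\%$ of integral binary $n$-ic forms $F$, ordered by height, the equation $F(x,y)=h$ has no solution in the ring of integers of any number field of degree at most $n-2$. The case of the field $\Q$ is the conjecture, recorded by Akhtari and Bhargava, that in this ordering almost all locally soluble Thue equations fail the integral Hasse principle. We deduce the result from a resultant inequality with optimal exponents: for almost all $F$, every nonzero integral binary form $G$ of degree $1\leq d\leq n-2$ satisfies $|\Res(F,G)|\geq H(F)^{d-\epsilon}H(G)^{n-1-d-\epsilon}$.
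\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $n\geq 3$, and let $h$ be a nonzero integer. We show in this article that a random \emph{Thue equation}
\begin{equation}\label{thue}
F(x,y)=h
\end{equation}
of degree $n$ has no solution in integers, and that it acquires no integral solution in any number field of degree at most $n-2$. Here $F$ runs over the integral binary forms of degree $n$, ordered by the \emph{height} $H(F)$, the largest absolute value of a coefficient.

Akhtari and Bhargava \cite{AB} proved that a positive proportion of the equations \eqref{thue} are soluble over $\R$ and over every $\Z_p$, but not over $\Z$. They recorded the folk conjecture that this happens for $100\%$ of the locally soluble equations. Part (i) of our first theorem is this conjecture for the ordering by height.

\begin{thm}\label{main}
Let $n\geq 3$ and let $h$ be a nonzero integer. Order by height the integral binary $n$-ic forms $F$ for which \eqref{thue} is soluble over $\R$ and over every $\Z_p$. Then, for $100\%$ of these forms,
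\begin{enumerate}[{\rm (i)}]
\item equation \eqref{thue} has no solution in $\Z^2;$ and more generally
\item there is no number field $K$ with $[K:\Q]\leq n-2$ such that \eqref{thue} has a solution in $\OO_K^2$.
\end{enumerate}
\end{thm}

The field $K$ in (ii) may depend on $F$, and its discriminant is not restricted. The proof saves a power of the height. If $N_h(n,X)$ counts the forms of height at most $X$ that represent $h$ over the ring of integers of some field of degree at most $n-2$, then
\begin{equation}\label{saving}
N_h(n,X)=O(X^{n+1-\gamma})
\end{equation}
for some $\gamma=\gamma(n)>0$.

A solution in a field of degree $d$ gives an integral binary form $G$ of degree $d$ whose resultant with $F$ is $\pm h^d$. We obtain Theorem~\ref{main} by finding how small such a resultant can be when $F$ is typical and $G$ is arbitrary.

\begin{thm}\label{res}
Let $n\geq 3$ and $0<\epsilon<1$. There exists $\gamma>0$ such that all but $O(X^{n+1-\gamma})$ of the integral binary $n$-ic forms $F$ with $H(F)\leq X$ have the following property. For $1\leq d\leq n-2$ and every nonzero integral binary form $G$ of degree $d$,
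\begin{equation}\label{resineq}
|\Res(F,G)|\geq X^{d-\epsilon}\,H(G)^{n-1-d-\epsilon}.
\end{equation}
\end{thm}

Both exponents are best possible. For the first, take $G=y^d$. For the second, if $F(T,1)$ has a real root, then Minkowski's theorem gives infinitely many $G$ with $|\Res(F,G)|\ll_F H(G)^{n-1-d}$. The range of $d$ is also the natural one. For $d=n-1$ and irreducible $F$, the resultant is a multiple of the norm form of a full module, so by Dirichlet's unit theorem it takes each of its nonzero values infinitely often.

For a fixed form $F$, results of Wirsing, Schmidt, and Ru and Wong give $|\Res(F,G)|\gg_F H(G)^{n-2d-\epsilon}$ whenever $\disc(F)\Res(F,G)\neq0$; see \cite{EvRes}. When $F$ has Galois group $S_n$, Schmidt's subspace theorem \cite{Sch} raises the exponent to $n-1-d-\epsilon$. Evertse and Gy\H{o}ry \cite{EG} gave lower bounds for resultants with constants depending on the splitting field of $FG$. All of these constants are ineffective, and so these results do not exclude one enormous solution for each $F$. Effective results for special pencils of norm form equations have been obtained by Amoroso, Masser and Zannier \cite{AMZ}.

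We turn to earlier work on the conjecture. Dietmann and Marmon \cite{DM} proved its analogue for the equations $ax^n+by^n=1$ under the ABC Conjecture. Bengoechea \cite{Ben} extended \cite{AB} to forms that fail the Hasse principle for many $h$ at once. Faye \cite{Faye} proved the conjecture on average over $h$, and showed for fixed $h$ that almost no $F$ has an integer solution of size at most $X^n/(\log X)^n$. A proof of (i) was put forward by Marques \cite{Mar}, but its lattice point count does not cover solutions that are much larger than $X$; see \cite[Remark~1.2]{Faye}. The closest analogue of (ii) that we know is the theorem of Bhargava, Gross and Wang \cite{BGW} that a positive proportion of locally soluble hyperelliptic curves have no point of odd degree. A proof of Vojta's conjecture has recently been announced, without the proofs being released \cite[\S1.4]{Tur}. We make no use of it.

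The conjecture is also stated in \cite{AB} for classes of forms ordered by discriminant. For irreducible cubic forms that version follows from \eqref{saving}: by Davenport's reduction theory and count \cite{Dav}, all but a proportion $\epsilon$ of the classes with $|\disc(F)|\leq Y$ contain a form of height $O_\epsilon(Y^{1/4})$. We do not treat the ordering by discriminant for $n\geq4$.

Our strategy is to compare the forms in a short pencil
$$F_t(x,y)=F(x,y)+ty^n,\qquad 0\leq t\leq X^\gamma,$$
and to show that, for most $F$, only boundedly many of them have a large solution. The roots of the $F_t$ usually generate independent fields. We show that the two halves of the method of Roth and Schmidt can nevertheless be applied to them as if they were the roots of a single form. The first half is a gap principle, for solutions of comparable size. Each such solution forces a zero of high order on a polynomial in $t$ of controlled degree. The second half concerns solutions of very different sizes, belonging to forms $F_{t_1},\dots,F_{t_m}$. Here the usual auxiliary polynomial is unavailable, because the degree of the compositum grows exponentially with $m$. We instead impose vanishing conditions along the forms $F_{zt_1},\dots,F_{zt_m}$ only to a finite order at $z=0$, where all the fields coincide. We also treat the coefficients of $F$ as variables, which keeps the height of the auxiliary polynomial small enough for Faltings' product theorem \cite{Fal}. Finally, we exclude solutions of moderate size by turning them into large solutions for a form of much smaller height.

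Several ingredients are borrowed. The passage to hyperplanes in an exterior power is Schmidt's \cite{Sch}. The use of semistability comes from Faltings and W\"ustholz \cite{FW}. The device that replaces moving linear forms by constant ones is due to Steinmetz \cite{Ste}, and was brought into Diophantine approximation by Vojta and Ru \cite{Voj,RV}. The use of Taylor coefficients with controlled denominators goes back to the theory of $G$-functions \cite{Bom}, and such coefficients are combined with widely separated approximations in the recent work \cite{OAI} on $\pi$. Section~\ref{poly} is in the spirit of Bombieri and Pila \cite{BP}.

In Section~\ref{prelim} we fix notation and state the approximation theorem, Theorem~\ref{systems}, on which our results rest. Section~\ref{poly} constructs small polynomial vectors along a pencil. We prove Theorem~\ref{systems} in Section~\ref{proofsystems}, and deduce Theorems~\ref{main} and~\ref{res} in Section~\ref{proofmain}.

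\section{Preliminaries}\label{prelim}

We identify a form $F=a_0x^n+\dots+a_ny^n$ with its coefficient vector. Its \emph{roots} are those of $f(T)=F(T,1)$, and $\alpha=(\alpha_1,\dots,\alpha_n)$ denotes an ordering of them. We write $\|\cdot\|$ for the largest absolute value of an entry or coefficient, and $\hgt$ for the absolute logarithmic projective height. The height of a hyperplane is that of its equation. Since the roots may be complex, we work with lattices over $\OO=\Z[\sqrt{-1}]$.

Throughout, we put
$$Z=X^\gamma.$$
Implied constants may depend on the fixed data of the statement being proved, but never on $\gamma$, $X$, $F$, or the parameters $Q$ and $A$ below. We choose $\gamma>0$ sufficiently small after all other constants, and then take $X$ sufficiently large. In particular, when $Q\geq X$, a factor $Z^{O(1)}$ is smaller than any prescribed positive power of $Q$.

Let $\Delta\in\Z[a_0,\dots,a_n]$ be a fixed nonzero homogeneous polynomial divisible by $a_0\,\disc(F)$. We call an integral form $F$ \emph{regular} if $H(F)\leq 2X$ and $|\Delta(F)|\geq (X/Z)^{\deg\Delta}$.

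\begin{lemma}\label{regular}
All but $O(X^{n+1}/Z)$ of the integral forms of height at most $2X$ are regular. If $F$ is regular, then on the complex polydisc $\|\Phi-F\|\leq X^{3/4}$ every factor $\Delta_1$ of $\Delta$ satisfies $|\Delta_1(\Phi)|\geq X^{\deg\Delta_1}Z^{-O(1)}$. The roots of $\Phi$ are holomorphic on this polydisc, and $|\alpha_j|$ and $|\alpha_j-\alpha_k|^{-1}$, for $j\neq k$, are at most $Z^{O(1)}$ there.
\end{lemma}

\begin{proof}
After a fixed unimodular change of variables, $\Delta$ contains a pure power of the last variable. If the other variables are given and $F$ is not regular, then the last variable lies within $X/Z$ of one of $\deg\Delta$ complex numbers. This proves the first assertion. On the polydisc, $\Delta$ varies by $O(X^{\deg\Delta-1/4})$, and each factor $\Delta_1$ is $O(X^{\deg\Delta_1})$. This gives the lower bounds. Applying them to $a_0$ and to the discriminant gives the assertions on the roots.
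\end{proof}

By \emph{weights} we mean real numbers $c_1,\dots,c_r\in[-1,1]$ with sum zero. For $Q>1$ and $\by\in\C^r$, put
$$|\by|_Q=\max_j Q^{-c_j}|y_j|.$$
Let $L(\alpha)$ be an invertible $r\times r$ matrix over $\Q(\alpha_1,\dots,\alpha_n)$, and let $0<\delta<1$. We say that a form with $n$ distinct roots is \emph{$\delta$-unstable at $Q$} if there are an ordering $\alpha$ of its roots, at which $L$ is defined and invertible, and a nonzero $\bx\in\OO^r$, such that
$$|L(\alpha)\bx|_Q\leq Q^{-\delta}.$$
A form that is $\delta$-unstable at some point of $[Q,Q^{1+\delta/2}]$ is $\delta/2$-unstable at~$Q$.

\begin{lemma}\label{span}
Let $Q\geq X$, and let $L\in\GL_r(\C)$ satisfy $\|L^{-1}\|\leq Z^{O(1)}$. Suppose that $|L\bx|_Q\leq Q^{-\delta/2}$ for some nonzero $\bx\in\OO^r$. Then the vectors $v\in\OO^r$ with $|Lv|_Q\leq Q^{\delta/(2r)}$ do not span $\C^r$.
\end{lemma}

\begin{proof}
Otherwise $\bx$ and $r-1$ of these vectors form a basis. Its determinant is a nonzero element of $\OO$ of absolute value at most $Z^{O(1)}Q^{-\delta/(2r)}<1$.
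\end{proof}

For $I\subseteq\{1,\dots,r\}$, put $c_I=\sum_{j\in I}c_j$. For a subspace $U\subseteq\C^r$, let $c(U)$ be the least value of $c_I$ over the sets $I$ for which the coordinates $y_j$, $j\in I$, restrict to a basis of the dual of $U$.

A \emph{system} consists of weights $c_1,\dots,c_r$, a representation $\rho:S_n\to\GL_r(\Q)$, and an $r\times r$ matrix $\Psi(\alpha)$ over $\Z[\alpha_1,\dots,\alpha_n]$ with $\det\Psi\neq0$, such that $L=\Psi^{-1}$ satisfies
\begin{equation}\label{equiv}
L(\sigma\alpha)=\rho(\sigma)L(\alpha)\qquad(\sigma\in S_n).
\end{equation}
The system is \emph{semistable} if $\sum_{\sigma\in S_n}c(\rho(\sigma)U)\leq0$ for every subspace $U\subseteq\C^r$.

\begin{thm}\label{systems}
Fix a semistable system and $0<\delta<1$. There exist $\ell_0\geq1$ and $\gamma>0$ such that only $O(X^{n+1-\gamma})$ integral forms of height at most $X$ are $\delta$-unstable at some $Q\geq X^{\ell_0}$.
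\end{thm}

The proof uses the arithmetic product theorem. Let $R$ be a nonzero multihomogeneous polynomial of degrees $d_0,\dots,d_m$ on $\P^{n_0}\times\dots\times\P^{n_m}$. Its \emph{index} at a point is the least value of $\sum k_i/d_i$ for which some partial derivative, of order $k_i$ in the $i$-th block of variables, is nonzero at that point.

\begin{thm}[Faltings \cite{Fal}, Evertse \cite{EvProd}]\label{product}
Given $n_0,\dots,n_m\geq1$ and $\tau>0$, there is a constant $C$ with the following property. Suppose that $R$ has integer coefficients, that $d_{i-1}\geq Cd_i$ for $1\leq i\leq m$, and that $R$ has index at least $\tau$ at an algebraic point $(z_0,\dots,z_m)$. Then, for some $i$, the point $z_i$ is a zero of a nonzero integral form $R_i$ with
$$\deg R_i\leq C,\qquad \log\|R_i\|\leq C\,(d_0+\log\|R\|)/d_i.$$
\end{thm}

The result in \cite{EvProd} provides a proper product subvariety through the point, with bounds for the degrees and heights of its factors and for the degree of its field of definition. One obtains $R_i$ by specializing the Chow form of a proper factor and taking the norm to $\Q$.

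\section{Polynomial vectors along a pencil}\label{poly}

In this section we construct integral polynomial vectors that are small along a whole pencil. We shall use the following remark twice.

\begin{lemma}\label{rank}
Let $\mathcal A$ be a finite-dimensional space of polynomials. A subspace of $\mathcal A^r$ of dimension greater than $(r-1)\dim\mathcal A$ contains $r$ vectors with nonzero determinant.
\end{lemma}

\begin{proof}
Otherwise the coordinates of all its vectors satisfy one nontrivial linear relation over the field of rational functions. Forgetting a suitable coordinate then embeds the subspace in $\mathcal A^{r-1}$.
\end{proof}

Let $Q\geq X$ and $\ell=\log Q/\log X$. Let $L(t)$ be a holomorphic $r\times r$ matrix on $|t|\leq X^{3/4}$ with $\|L(t)^{\pm1}\|\leq Z^{O(1)}$. For $v\in\C[t]^r$, put
$$[v]=\max_{|t|\leq 2Z}|L(t)v(t)|_Q.$$

\begin{lemma}\label{vectors}
Fix $0<\eta<1$. There is a positive integer $D=O(\ell)$ for which at least one of the following holds:
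\begin{enumerate}[{\rm (a)}]
\item some nonzero $v\in\OO[t]^r$ of degree at most $D$ has $[v]<Q^{-\eta};$
\item there are $v_1,\dots,v_r\in\OO[t]^r$ of degree at most $D$, with nonzero determinant, such that $[v_j]\leq Q^{2r\eta}$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $N=\lceil6\ell\rceil$, $D=\lceil4/\eta\rceil N$ and $R=r(D+1)$. Identify the vectors of degree at most $D$ with $\C^R$. The polydisc $\|v\|\leq Q^2$ has volume at least $Q^{4R}$. For $v$ in this polydisc, write $L(t)v(t)=\sum_k\by_kt^k$. Cauchy's estimate for $L$ gives
$$\|\by_k\|\leq Z^{O(1)}Q^2X^{-\frac34\max(0,k-D)}.$$
For $k\leq D+N$ and $j\leq r$, divide the range of the $j$-th coordinate of $\by_k$ into squares of side $Q^{c_j}$. Since $\sum c_j=0$, this divides the polydisc into at most $(Z^{O(1)}Q^{4r})^{D+N+1}$ cells. One of them has volume at least $Z^{-O(D)}Q^{-4rN}$. The difference $v$ of two points of that cell satisfies
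$$[v]\leq Z^{O(D)}\bigl(1+Q^3X^{-N/2}\bigr)\leq Z^{O(D)},$$
where the two terms come from $k\leq D+N$ and from $k>D+N$. Hence the unit ball of $[\,\cdot\,]$ has volume at least $Z^{-O(DR)}Q^{-4rN}$.

Let $\lambda_1\leq\dots\leq\lambda_R$ be the successive minima of $\OO^R$ for this norm, defined by linear independence over $\C$. Each occurs twice among the real minima. Since $Z^{O(D)}=Q^{O(\gamma)}$, Minkowski's second theorem gives
$$(\lambda_1\cdots\lambda_R)^{1/R}\leq Z^{O(D)}Q^{2N/D}\leq Q^\eta.$$
If (a) fails, then $\lambda_1\geq Q^{-\eta}$. It follows that $\lambda_{R-D}^{D+1}\leq Q^{2\eta R}$, that is, $\lambda_{R-D}\leq Q^{2r\eta}$. As $R-D>(r-1)(D+1)$, Lemma~\ref{rank} gives (b).
\end{proof}

\section{Proof of Theorem \ref{systems}}\label{proofsystems}

We bound the number of unstable forms in a pencil $F_t=F+ty^n$, where $t$ is an integer in $[0,Z]$. Subsection~\ref{transport} provides the arithmetic input. In Subsection~\ref{onescale} we treat a single value of $Q$. In Subsections~\ref{hyperplanes}--\ref{manyscales} we treat widely separated values of $Q$, and in Subsection~\ref{count} we sum over all pencils.

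The polynomial $(\det\Psi)^2$ is symmetric by \eqref{equiv}, so it is a homogeneous polynomial in the coefficients of $F$ divided by a power of $a_0$. We take $\Delta$ to be the product of this numerator, of $a_0\,\disc(F)$, and of the discriminant of $\disc(F_t)$ as a polynomial in $t$. The last factor is not identically zero, as $F=x^n+xy^{n-1}$ shows.

Let $F$ be regular. Then $\|L^{\pm1}\|\leq Z^{O(1)}$ on the polydisc of Lemma~\ref{regular}. Moreover, the monodromy group of $f(T)+t$ over the $t$-line is transitive and is generated by transpositions, so it is $S_n$.

\subsection{The transport matrix has small denominators}\label{transport}

Let $\Phi$ be an integral form with $H(\Phi)\leq3X$ and $\Delta(\Phi)\neq0$; for example, $\Phi=F_t$. For a small complex form $w$, put
$$M_\Phi(w)=\Psi(\alpha(\Phi+w))\,\Psi(\alpha(\Phi))^{-1},$$
where the ordering of the roots varies continuously. By \eqref{equiv}, this matrix does not depend on the ordering.

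\begin{lemma}\label{denominators}
There are a constant $C_0\geq1$ and a positive integer $q\leq X^{C_0}$ such that $M_\Phi(qw)\in\GL_r(\Z[[w_0,\dots,w_n]])$.
\end{lemma}

\begin{proof}
The Taylor coefficients of $M_\Phi$ are rational, since Galois conjugation only reorders the roots. Put $\varphi(T)=\Phi(T,1)$, and let $u$ be a large fixed power of $|\Delta(\Phi)|$. Write the root of $\Phi+u^2w$ near $\alpha_j$ as $\alpha_j+u\zeta_j$. Then
\begin{equation}\label{newton}
\zeta_j=-\frac{u}{\varphi'(\alpha_j)}\Bigl(w(\alpha_j+u\zeta_j,1)+\sum_{k\geq2}\frac{\varphi^{(k)}(\alpha_j)}{k!}u^{k-2}\zeta_j^k\Bigr).
\end{equation}
The right side is a polynomial in $\zeta_j$ and the $w_k$ whose coefficients are algebraic integers. By iteration, $\zeta_j$ is a power series in $w$ with algebraic integer coefficients. If the power defining $u$ is large enough, the same is true of
$$M_\Phi(u^2w)-1=\bigl(\Psi(\alpha+u\zeta)-\Psi(\alpha)\bigr)\Psi(\alpha)^{-1}.$$
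Since $M_\Phi(0)=1$, we may take $q=u^2$.
\end{proof}

\subsection{Few of the $F_t$ are unstable at any one scale}\label{onescale}

\begin{prop}\label{gap}
Let $\ell_0$ be sufficiently large, let $F$ be regular, and let $Q\geq X^{\ell_0}$. Then $F_t$ is $\delta/2$-unstable at $Q$ for only $O(1)$ integers $t\in[0,Z]$.
\end{prop}

\begin{proof}
We may fix one of the $n!$ holomorphic orderings of the roots, and put $L(t)=L(\alpha(F_t))$. Apply Lemma~\ref{vectors} with $\eta=\delta/(8r^2)$, and set $J=\lfloor\eta\ell/(2C_0)\rfloor$. For large $\ell_0$ we have $J\geq2r$ and $D=O(J)$.

Let $v\in\OO[t]^r$, let $t_0\in[0,Z]$ be an integer, and write
$$\by(t)=L(t)v(t)=\sum_k\by_k(t-t_0)^k.$$
The matrix $L(t_0)^{-1}L(t)$ is the inverse of $M_{F_{t_0}}((t-t_0)y^n)$. Lemma~\ref{denominators} and Cauchy's estimate therefore give
\begin{equation}\label{jets}
q^k\by_k\in L(t_0)\OO^r,\qquad |q^k\by_k|_Q\leq Q^{\eta/2}[v]\qquad(0\leq k\leq J).
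\end{equation}

We first exclude alternative (a). Let $v$ be as in (a), and let $U\neq0$ be the span of the values of $\by(t)$. By analytic continuation and \eqref{equiv}, $U$ is stable under $\rho(S_n)$. Semistability gives a set $I$ with $c_I\leq0$ such that the $y_j$, $j\in I$, are coordinates on $U$.

The Wronskian $W(t)$ of the functions $y_j(t)$, $j\in I$, is not identically zero. Monodromy multiplies it by $\det(\rho(\sigma)|_U)=\pm1$. After multiplication by a bounded power of $\Delta(F_t)$, it is a polynomial of degree $O(D)$ in $t$ and of bounded degree in the roots. Thus $W^2$ is a rational function with $O(D)$ zeros, counted with multiplicity. Since $Z$ is large, we can choose $t_0$ at which $W$ vanishes to order at most $J-r$. Then $\by_0,\dots,\by_J$ span $U$. Indeed, a nonzero linear form on $U$ that killed them all would make $W$ vanish to order at least $J+2-\dim U$.

By \eqref{jets}, $U$ has a basis of vectors in $L(t_0)\OO^r$, each of norm at most $Q^{-\eta/2}$. The minor $\beta$ of this basis in the rows $I$ satisfies $0<|\beta|\ll Q^{-\eta/2}$. Galois conjugation over $\Q(\sqrt{-1})$ replaces $L(t_0)$ by some $\rho(\sigma)L(t_0)$, and so multiplies $\beta$ by $\pm1$. Hence $\beta^2$ is a nonzero element of $\Q(\sqrt{-1})$ with denominator at most $X^{O(1)}$. This forces $|\beta|\geq X^{-O(1)}$, a contradiction for large $\ell_0$.

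Thus alternative (b) holds. Suppose that $F_{t_0}$ is $\delta/2$-unstable at $Q$ for our ordering. We have $\eta/2+2r\eta\leq\delta/(2r)$. By \eqref{jets} and Lemma~\ref{span}, the Taylor coefficients at $t_0$ of order at most $J$ of all the vectors $L(t)v_j(t)$ lie in one hyperplane. So $\det(v_1,\dots,v_r)$ vanishes to order greater than $J$ at $t_0$. This determinant is a nonzero polynomial of degree at most $rD$, and there are therefore at most $rD/J=O(1)$ such $t_0$.
\end{proof}

\subsection{Construction of a hyperplane from each unstable form}\label{hyperplanes}

The next lemma follows Schmidt's argument \cite{Sch}. We include the proof in order to control the dependence on $F$.

\begin{lemma}\label{hyperplane}
There are constants $0<\theta<1$ and $\kappa\geq2$ with the following property. Let $\ell_0$ be sufficiently large, let $F$ be regular, and let $t\in[0,Z]$ be an integer. Suppose that $F_t$ has Galois group $S_n$ over $\Q(\sqrt{-1})$ and is $\delta$-unstable at $Q\geq X^{\ell_0}$, for the ordering $\alpha$. Then there are $1\leq p<r$, real numbers $e_1,\dots,e_s\in[-\kappa,\kappa]$ with sum zero, where $s=\binom rp$, and a nonsingular $s\times s$ matrix $V$ over $\OO$, such that the map
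$$\xi\longmapsto\by=(\wedge^pL(\alpha))V\xi$$
has the following properties:
\begin{enumerate}[{\rm (i)}]
\item if $|\xi_1|,\dots,|\xi_{s-1}|\leq1$ and $|\xi_s|\leq Q^{-2\kappa}$, then $|y_j|\leq Q^{e_j-\theta}$ for all $j;$
\item the image $\HH$ of the hyperplane $\xi_s=0$ satisfies $\hgt(\HH)\geq\theta\log Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $L=L(\alpha)$, and let $\lambda_1\leq\dots\leq\lambda_r$ be the successive minima of $\OO^r$ for the norm $|L\bx|_Q$. They lie in $[Q^{-2},Q^2]$, their product lies between $Z^{-O(1)}$ and $Z^{O(1)}$, and $\lambda_1\leq Q^{-\delta}$. Hence $r\geq2$, and $\lambda_k/\lambda_{k+1}\leq Q^{-\delta/r}$ for some $k$.

Let $v_1,\dots,v_r$ realize the minima, and put $L_j(\bx)=Q^{-c_j}(L\bx)_j$. After renumbering the $L_j$ together with their weights, and adding to each $v_l$ an $\OO$-combination of its predecessors, we may assume that
\begin{equation}\label{davenport}
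|L_j(v_l)|\ll\min(\lambda_j,\lambda_l).
\end{equation}
This is Davenport's lemma, in the form given by Evertse \cite{EvSub}, and it is proved by induction on $r$. Renumber so that $L_r=\sum_{j<r}u_jL_j$ on the span of $v_1,\dots,v_{r-1}$, with all $|u_j|\leq1$, and apply the inductive hypothesis to that span. Choose a complex combination of $v_1,\dots,v_{r-1}$ at which $L_1,\dots,L_{r-1}$ take the same values as at $v_r$. Round its coefficients to $\OO$ and subtract it from $v_r$. Then $|L_j(v_r)|\ll\lambda_j$ for $j<r$. The value of $L_r-\sum u_jL_j$ at $v_r$ has not changed, so also $|L_r(v_r)|\ll\lambda_r$.

Put $p=r-k$ and $I_0=\{k+1,\dots,r\}$. For a set $I$ of $p$ indices, write $\lambda_I=\prod_{j\in I}\lambda_j$ and $v_I=\bigwedge_{j\in I}v_j$. Define
$$b_I=Q^{c_I}\lambda_I\quad(I\neq I_0),\qquad b_{I_0}=Q^{c_{I_0}-\delta/r}\lambda_{I_0}.$$
By \eqref{davenport}, the $I$-th coordinate of $(\wedge^pL)v_{I'}$ is $O(Q^{c_I}\min(\lambda_I,\lambda_{I'}))$. For $I'\neq I_0$ this is $O(b_I)$. The product of the $b_I$ is at most $Z^{O(1)}Q^{-\delta/r}$, so their geometric mean $b$ is at most $Q^{-2\theta}$ if $\theta$ is small. Define $e_I$ by $b_I=bQ^{e_I}$, and put $\kappa=6r+1$. Take as the first $s-1$ columns of $V$ the $v_{I'}$ with $I'\neq I_0$, and as the last column a standard basis vector outside their span. Then (i) holds.

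Let $\omega$ be a primitive vector over $\OO$ proportional to $v_1\wedge\dots\wedge v_k$. The hyperplane $\HH$ is the kernel of exterior multiplication by $(\wedge^kL)\omega$. The entries of $L^{\pm1}$ have height $O(\log X)$, so
$$\hgt(\HH)=\log\|\omega\|+O(\log X).$$
Let $U$ be the span of $Lv_1,\dots,Lv_k$. The spaces $\rho(\sigma)U$ are Galois conjugates of $U$, so they all have the same value of $c$. Semistability gives $c(U)\leq0$. Thus some coordinate $\beta$ of $(\wedge^kL)\omega$ satisfies $0<|\beta|\ll\lambda_1\cdots\lambda_k$. Now
$$(\lambda_1\cdots\lambda_k)^r=(\lambda_1\cdots\lambda_r)^k\prod_{j\leq k<l}\frac{\lambda_j}{\lambda_l}\leq Z^{O(1)}Q^{-\delta/r}.$$
On the other hand, $\beta$ has degree at most $2\cdot n!$ and height at most $\log\|\omega\|+O(\log X)$. Liouville's inequality gives
$$\log\|\omega\|\geq\frac{\delta}{2r^2\,n!}\log Q-O(\log X).$$
This proves (ii) for small $\theta$ and large $\ell_0$.
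\end{proof}

\subsection{Construction of an auxiliary polynomial}\label{auxiliary}

Let $m$ be a large integer and let $\Omega$ be large in terms of $m$. Let $F$ be regular. A \emph{chain} for $F$ consists of integers $t_1,\dots,t_m\in[0,Z]$ and numbers $Q_1,\dots,Q_m$ with
\begin{equation}\label{chain}
Q_1\geq X^\Omega,\qquad Q_{i+1}\geq Q_i^\Omega,
\end{equation}
such that each $F_{t_i}$ has Galois group $S_n$ over $\Q(\sqrt{-1})$ and is $\delta$-unstable at $Q_i$.

Suppose that we have a chain. Let $p_i$, $s_i$, $e^{(i)}$, $V_i$ and $\HH_i$ be given by Lemma~\ref{hyperplane}. Choose a real number $A$ that is large compared with $\log Q_m$, and put
\begin{equation}\label{parameters}
\begin{aligned}
B_i&=\Bigl\lfloor\frac{A}{\log Q_i}\Bigr\rfloor,&\qquad
N&=\Bigl\lceil\frac{2\kappa mA}{\log X}\Bigr\rceil,\\
D&=\Bigl\lfloor\frac{\theta mA}{16\log X}\Bigr\rfloor,&\qquad
J&=\Bigl\lfloor\frac{\theta A}{16C_0\log X}\Bigr\rfloor.
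\end{aligned}
\end{equation}
Then $A/2\leq B_i\log Q_i\leq A$, $\sum B_i\leq N$, $D\leq N\leq40\kappa D/\theta$, and $J/D\geq1/(2mC_0)$.

For $\|\Phi-F\|\leq1$ and $|z|\leq X^{1/2}$, the form $\Phi+zt_iy^n$ lies in the polydisc of Lemma~\ref{regular}. Let $\alpha^{(i)}(\Phi,z)$ be its roots, ordered holomorphically so that $\alpha^{(i)}(F,1)$ is the ordering used in Lemma~\ref{hyperplane}. Put
$$\Psi_i(\Phi,z)=\wedge^{p_i}\Psi(\alpha^{(i)}(\Phi,z)).$$
At $z=0$, the $m$ tuples $\alpha^{(i)}$ are orderings of the same $n$ numbers.

We consider polynomials $P(\Phi,z;\bx_1,\dots,\bx_m)$ that are homogeneous of degree $D$ in the $n+2$ variables $(\Phi,z)$ and homogeneous of degree $B_i$ in the $s_i$ variables $\bx_i$. For such a polynomial, write
\begin{align*}
\tilde P(\Phi,z;\by)&=P\bigl(\Phi,z;\Psi_1(\Phi,z)\by_1,\dots,\Psi_m(\Phi,z)\by_m\bigr)\\
&=\sum_\nu P_\nu(\Phi,z)\,\by^\nu.
\end{align*}
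Here $\nu=(\nu_1,\dots,\nu_m)$, and $\nu_i$ is an exponent vector of length $s_i$ and sum $B_i$. Put $e(\nu)=\sum_i(e^{(i)}\cdot\nu_i)\log Q_i$, and call $\nu$ \emph{heavy} if $e(\nu)>\theta mA/16$.

\begin{lemma}\label{siegel}
If $m$ is sufficiently large in terms of the system and $\delta$, then there is a nonzero $P$ with integer coefficients and $\|P\|\leq Z^{O(N)}$ such that, for every heavy $\nu$, the function $P_\nu$ vanishes to order at least $N$ along $z=0$.
\end{lemma}

\begin{proof}
In this proof the implied constants do not depend on $m$. Let $\mathcal N$ be the number of all $\nu$. For a uniformly random $\nu$, the number $e(\nu)$ is a sum of $m$ independent terms of mean zero, each bounded by $\kappa A$. By Hoeffding's inequality, at most $\mathcal N\exp(-\theta^2m/(512\kappa^2))$ of the $\nu$ are heavy.

Each $P_\nu$ is homogeneous of degree $D$ in $(\Phi,z)$. It is therefore enough to impose the vanishing when $\Phi=\prod_j(x-\alpha_jy)$, with $\alpha_1,\dots,\alpha_n$ independent variables. Let $u\in\Z[\alpha]$ be the discriminant of this form, and replace $z$ by $u^2z$. By \eqref{newton} with $w=zt_iy^n$, the roots of $\Phi+u^2zt_iy^n$ lie in $\Z[\alpha][[z]]$. By homogeneity, their $k$-th coefficients have degree $O(k+1)$ in $\alpha$. Hence, for $k<N$, the coefficient of $z^k$ in $P_\nu(\Phi,u^2z)$ is a polynomial of degree $O(N)$ in $\alpha_1,\dots,\alpha_n$. Its coefficients are integral linear forms in the coefficients of $P$. Each heavy $\nu$ thus imposes $O(N^{n+1})$ linear equations.

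These equations have coefficients of size at most $Z^{O(N)}$. To see this, let $P$ be a monomial, and apply Cauchy's estimate on the torus where $|\alpha_j|=2j$, where $|z|$ is a small constant multiple of $1/Z$, and where the coordinates of the $\by_i$ have modulus $1$. The roots remain bounded and separated there, so $\tilde P(\Phi,u^2z;\by)$ is at most $e^{O(N)}$ in absolute value.

The number of unknowns is $\mathcal N\binom{D+n+1}{n+1}\gg\mathcal NN^{n+1}$. For large $m$ this is at least twice the number of equations. It is also at most $e^{O(N)}$, so Siegel's lemma gives $P$.
\end{proof}

We fix such an $m$. From now on, constants may depend on it.

\subsection{Most pencils contain no chain}\label{manyscales}

\begin{prop}\label{nochain}
Let $\Omega$ be sufficiently large. If a regular form $F$ admits a chain, then $F$ is a zero of a nonzero polynomial in $\Z[a_0,\dots,a_n]$ of degree $O(1)$ whose coefficients are at most $Z^{O(1)}$ in absolute value.
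\end{prop}

\begin{proof}
Take $P$ from Lemma~\ref{siegel}. We first show that $\tilde P$ is small. For $\|\Phi-F\|\leq1$ and $|z|\leq X^{1/2}$, we have $|P_\nu(\Phi,z)|\leq X^DZ^{O(N)}$. For heavy $\nu$, Schwarz's lemma improves this at $z=1$ by the factor $X^{-N/2}\leq e^{-\kappa mA}$. Let
\begin{equation}\label{substitution}
\by_i=\Psi_i(F,1)^{-1}V_i\xi_i,
\end{equation}
with each $\xi_i$ in the polydisc of Lemma~\ref{hyperplane}(i). Then $|\by^\nu|\leq\exp(e(\nu)-\theta mA/2)$, and $e(\nu)\leq\kappa mA$ for every $\nu$. Also $X^D\leq e^{\theta mA/16}$ and $Z^{O(N)}=e^{O(\gamma A)}$. Summing over $\nu$, we obtain
\begin{equation}\label{small}
|\tilde P(\Phi,1;\by)|\leq Z^{O(N)}e^{-3\theta mA/8}\leq e^{-\theta mA/4}.
\end{equation}

Next we show that $\tilde P$ vanishes to high order. With the substitution \eqref{substitution} and $\Phi=F+w$, we have
$$\tilde P(F+w,1;\by)=P\Bigl(F+w,1;\ \bigl((\wedge^{p_i}M_{F_{t_i}}(w))V_i\xi_i\bigr)_{1\leq i\leq m}\Bigr).$$
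Let $q\leq X^{mC_0}$ be the product of the integers that Lemma~\ref{denominators} attaches to the $F_{t_i}$. Consider a monomial in $w,\xi_1,\dots,\xi_m$ that has degree at most $J$ in $w$ and, for each $i$, degree at most $\theta B_i/(16\kappa)$ in the last coordinate of $\xi_i$. Its coefficient lies in $q^{-J}\OO$, and $q^J\leq e^{\theta mA/16}$. By \eqref{small} and Cauchy's estimate, this coefficient has absolute value at most
$$e^{-\theta mA/4}\prod_iQ_i^{\theta B_i/8}\leq e^{-\theta mA/8}.$$
It is therefore zero. So at every point of $\{F\}\times\HH_1\times\dots\times\HH_m$, the holomorphic function $\tilde P(\Phi,1;\by)$ has index at least
$$\tau=\min\Bigl(\frac1{2mC_0},\frac{\theta}{16\kappa}\Bigr)$$
with respect to $(D,B_1,\dots,B_m)$.

We now pass to a polynomial by taking a norm. Put $g=(n!)^m$ and
$$R(\Phi;\by)=a_0^{k}\prod_{\sigma_1,\dots,\sigma_m\in S_n}P\Bigl(\Phi,1;\ \bigl(\wedge^{p_i}\Psi(\sigma_i\alpha^{(i)}(\Phi,1))\,\by_i\bigr)_{1\leq i\leq m}\Bigr),$$
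where $a_0$ is the leading coefficient of $\Phi$. No factor is identically zero, because $P(\Phi,1;\bx)\neq0$ and $\Psi$ is invertible. The product is symmetric in each tuple $\alpha^{(i)}$, and has degree $O(B_1)$ in these tuples. So $R$ is a nonzero polynomial with integer coefficients for some $k=O(B_1)$. Estimating it on the unit torus, where all the roots are $O(Z)$, gives $\|R\|\leq Z^{O(N)}$.

For large $\Omega$ we have $k\leq gD$, and we homogenize $R$ in $\Phi$ to degree $d_0=2gD$. Its degree in $\by_i$ is $d_i=gB_i$. One factor of $R$ is $\tilde P(\Phi,1;\by)$, and the others are holomorphic near $\Phi=F$. Hence $R$ has index at least $\tau/(2g)$ at all points $((F:1),\by_1,\dots,\by_m)$ with $0\neq\by_i\in\HH_i$. By \eqref{chain} and \eqref{parameters}, the ratios $d_{i-1}/d_i$ are as large as Theorem~\ref{product} requires once $\Omega$ is large. Moreover,
$$\frac{d_0+\log\|R\|}{d_0}=O(\log Z),\qquad\frac{d_0+\log\|R\|}{d_i}=O(\gamma\log Q_i)\quad(i\geq1).$$

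For each $i\geq1$, only finitely many integral forms satisfy the bounds of Theorem~\ref{product}. None of them vanishes identically on $\HH_i$. Indeed, such a form would be divisible by the equation of $\HH_i$, and Gelfond's inequality would give $\hgt(\HH_i)=O(\gamma\log Q_i)$. For small $\gamma$ this contradicts Lemma~\ref{hyperplane}(ii). We may therefore choose algebraic points $\by_i\in\HH_i$ at which none of these forms vanishes. Theorem~\ref{product} must then hold with $i=0$, which is the assertion.
\end{proof}

\subsection{The unstable forms have density zero}\label{count}

Fix $\Omega$ as in Proposition~\ref{nochain}, and take $\ell_0\geq\Omega$ large enough for Proposition~\ref{gap}. By the quantitative Hilbert irreducibility theorem \cite{Coh}, applied to $(T^2+1)f(T)$, all but $O(X^{n+1/2}\log X)$ forms of height at most $X$ have Galois group $S_n$ over $\Q(\sqrt{-1})$. Let $\mathcal E$ be the set of those that have this Galois group and are $\delta$-unstable at some $Q\geq X^{\ell_0}$.

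Call $F$ \emph{good} if it is regular and admits no chain. Proposition~\ref{nochain} involves at most $Z^{O(1)}$ polynomials, and each has $O(X^n)$ integral zeros of height at most $2X$. So all but $O(X^{n+1}/Z)$ forms of height at most $2X$ are good.

Let $F$ be good. For each integer $t\in[0,Z]$ with $F_t\in\mathcal E$, choose a corresponding value of $Q$. Since there is no chain, a greedy choice covers these values by fewer than $m$ intervals of the form $[Q,Q^\Omega)$, and hence by $O(1)$ intervals of the form $[Q,Q^{1+\delta/2}]$, all with $Q\geq X^{\ell_0}$. By Proposition~\ref{gap}, there are $O(1)$ such $t$.

Each member of $\mathcal E$ equals $F_t$ for more than $Z$ pairs $(F,t)$ with $H(F)\leq2X$ and $0\leq t\leq Z$. Therefore
$$Z\cdot\#\mathcal E\ll X^{n+1}+Z\cdot\frac{X^{n+1}}Z,$$
and Theorem~\ref{systems} follows. \qed

\section{Proofs of Theorems \ref{main} and \ref{res}}\label{proofmain}

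Fix $1\leq d\leq n-2$, put $r=d+1$, and fix weights $c_1\leq\dots\leq c_r$. To $\bx=(x_0,\dots,x_d)$ we attach the polynomial $g(T)=\sum_kx_kT^k$. In this section, unless a system is named, instability refers to the Vandermonde matrix given by
$$L(\alpha)\bx=(g(\alpha_1),\dots,g(\alpha_r)),$$
and regularity refers to $\Delta=a_0\,\disc(F)$. This matrix does not satisfy \eqref{equiv}. In Subsection~\ref{large} we reduce to finitely many matrices that do. In Subsection~\ref{moderate} we extend the result to all $Q\geq X$, and in Subsection~\ref{conclusion} we deduce the theorems.

\subsection{Few forms are unstable at a large scale}\label{large}

\begin{prop}\label{largescales}
Let $0<\delta<1$. There exist $\ell_0\geq1$ and $\gamma>0$ such that only $O(X^{n+1-\gamma})$ integral forms of height at most $X$ are $\delta$-unstable at some $Q\geq X^{\ell_0}$.
\end{prop}

\begin{proof}
Let $S$ be a large integer, and let $\mathcal A_S\subset\Q[\alpha_1,\dots,\alpha_n]$ consist of the polynomials of degree less than $S$ in each variable. Regard $\mathcal A_S^r$ as the space of polynomials $\sum_kx_k\phi_k(\alpha)$ with $\phi_k\in\mathcal A_S$, and let $E$ be its dual. Evaluation at $(\bx,\alpha)$ defines a vector ${\rm ev}(\bx,\alpha)\in E\otimes\C$. The group $S_n$ acts on $E$ in such a way that ${\rm ev}(\bx,\sigma\alpha)=\sigma\,{\rm ev}(\bx,\alpha)$.

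The products $g(\alpha_j)\phi$, with $j\leq r$ and $\phi$ a monomial in $\mathcal A_{S-d}$, are linearly independent elements of $\mathcal A_S^r$. Give $g(\alpha_j)\phi$ the weight $c_j$. Complete these products to a basis by adding
$$r'=r\bigl(S^n-(S-d)^n\bigr)=O(S^{n-1})$$
elements, each of weight $1$. This basis is a set of coordinates on $E$, and we define $c(U)$ for subspaces $U\subseteq E\otimes\C$ as before. If $F$ has height at most $X$ and $|L(\alpha)\bx|_Q\leq Q^{-\delta}$, then $\|\bx\|\leq X^{O(1)}Q^{1-\delta}$. Hence each coordinate of ${\rm ev}(\bx,\alpha)$ of weight $\lambda$ has absolute value at most
\begin{equation}\label{evbound}
X^{O(1)}Q^{\lambda-\delta}.
\end{equation}

We claim that
\begin{equation}\label{almost}
c(U)\leq r'\quad\text{for every $S_n$-stable subspace $U$.}
\end{equation}
Let $r_j$ be the rank on $U$ of the sum of $j$ of the spaces $g(\alpha_l)\mathcal A_{S-d}$. By symmetry this does not depend on which $j$ spaces are chosen. Since rank is submodular, the differences $r_j-r_{j-1}$ are nonincreasing. Choosing coordinates on $U$ in order of increasing weight gives
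$$c(U)\leq\sum_{j=1}^rc_j(r_j-r_{j-1})+r'.$$
The sum is at most $0$, because the $c_j$ are nondecreasing and have sum zero. This proves \eqref{almost}.

The number $c(U)$ is the total weight of the filtration induced on $U$ by the subspaces $E^{(\lambda)}$ on which all coordinates of weight less than $\lambda$ vanish. Put $\bar c(U)=\frac1{n!}\sum_\sigma c(\sigma U)$. Let
$$0=E_0\subset E_1\subset\dots\subset E_k=E\otimes\C$$
be the Harder--Narasimhan filtration for $\bar c$ (see \cite{FW}). Thus the slopes
$$\mu_j=\frac{\bar c(E_j)-\bar c(E_{j-1})}{\dim E_j-\dim E_{j-1}}$$
are strictly decreasing, and $\bar c(U)-\bar c(E_{j-1})\leq\mu_j\dim(U/E_{j-1})$ whenever $E_{j-1}\subseteq U\subseteq E_j$. By uniqueness, each $E_j$ is stable under $S_n$ and under the automorphisms of $\C$, so it is defined over $\Q$.

Choose a rational basis of $E$ adapted both to the $E_j$ and to the $E^{(\lambda)}$. Each new coordinate is a combination of old coordinates of no greater weight, so \eqref{evbound} still holds. The quotient $E_j/E_{j-1}$ now has coordinates with weights $\lambda\in[-1,1]$ of mean $\mu_j$, and it carries a rational representation $\rho_j$ of $S_n$. By Hilbert's Theorem~90 there is an invertible matrix $L_j$ over $\Q(\alpha)$ satisfying \eqref{equiv} for $\rho_j$. After dividing it by a symmetric polynomial, we may assume that $\Psi_j=L_j^{-1}$ has entries in $\Z[\alpha]$. With the weights $(\lambda-\mu_j)/2$, this is a semistable system.

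Let $U$ be the largest $E_j$ with $\mu_j>\delta/2$, or $0$ if there is none. Then $c(U)\geq\frac\delta2\dim U$. By \eqref{almost}, $\dim U\leq2r'/\delta$, and we fix $S$ so large that this is less than $S^n$. By Lemma~\ref{rank}, the annihilator of $U$ in $\mathcal A_S^r$ contains $r$ vectors whose determinant is a nonzero polynomial in $\alpha$. Discard the $O(X^n)$ forms for which this determinant, or one of the $\det\Psi_j$, vanishes at some ordering of the roots.

Let $F$ be one of the remaining forms, and suppose that it is $\delta$-unstable at $Q$, with data $(\bx,\alpha)$. Then ${\rm ev}(\bx,\alpha)\notin U$. So this vector lies in $E_j\setminus E_{j-1}$ for some $j$ with $\mu_j\leq\delta/2$. Let $\by\neq0$ be its image in $E_j/E_{j-1}$. The vector $\Psi_j(\alpha)\by$ is fixed by Galois conjugation over $\Q(\sqrt{-1})$, and it has a denominator of size at most $X^{O(1)}$. Clear this denominator. By \eqref{evbound}, $F$ is $\delta/8$-unstable at $Q^2$ for the $j$-th system, provided that $Q$ exceeds a sufficiently large fixed power of $X$. Theorem~\ref{systems}, applied to each of the $k$ systems, completes the proof.
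\end{proof}

\subsection{Few forms are unstable at any scale}\label{moderate}

\begin{prop}\label{allscales}
Let $0<\delta<1$. There exists $\gamma'>0$ such that only $O(X^{n+1-\gamma'})$ integral forms of height at most $X$ are $\delta$-unstable at some $Q\geq X$.
\end{prop}

\begin{proof}
Put $\eta=\delta/(8r^2)$. Let $\ell_0$ and $\ell_1$ be the exponents that Proposition~\ref{largescales} gives for $\delta$ and for $\eta$. The range $[X,X^{\ell_0}]$ is covered by $O(1)$ intervals $[Q,Q^{1+\delta/2}]$. It therefore suffices to fix $Q$ in this range and to bound the size of the set $\mathcal E$ of forms of height at most $X$ that are $\delta/2$-unstable at $Q$.

Put $Y=X^{1/(2\ell_1)}$. We use Sections~\ref{prelim} and~\ref{poly} with $Y$ in place of $X$, so that now $Z=Y^\gamma$. Choose a prime $p$ with $X/Y\leq p\leq2X/Y$; then $p>Z$. For each integer $t\in[1,Z]$, every integral form of height at most $X$ can be written as
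\begin{equation}\label{decomposition}
pF^*+tB,
\end{equation}
where $F^*$ and $B$ are integral forms, the coefficients of $B$ lie in $[0,p)$, and $H(F^*)\leq2Y$. The form \eqref{decomposition} has the same roots as $F^*+tB/p$.

Call $F^*$ \emph{good} if it is regular and is not $\eta$-unstable at $Q$. We have $Q\geq(2Y)^{\ell_1}$. So, for small $\gamma$, Lemma~\ref{regular} and Proposition~\ref{largescales} show that all but $O(Y^{n+1}/Z)$ of the forms $F^*$ are good.

Fix a good $F^*$, any $B$, and a holomorphic ordering of the roots. Apply Lemma~\ref{vectors} to $L(t)=L(\alpha(F^*+tB/p))$. Here $D=O(1)$, because $\log Q/\log Y\leq2\ell_0\ell_1$. Alternative (a) is impossible: the lowest nonzero coefficient $\bx$ of $v$ would satisfy $|L(0)\bx|_Q\leq[v]<Q^{-\eta}$ by Cauchy's estimate, and $F^*$ would not be good. Hence (b) holds. By Lemma~\ref{span}, the polynomial $\det(v_1,\dots,v_r)$ vanishes at each integer $t\in[1,Z]$ for which \eqref{decomposition} is $\delta/2$-unstable at $Q$ in our ordering. Thus \eqref{decomposition} belongs to $\mathcal E$ for at most $n!\,rD=O(1)$ values of $t$.

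Counting the triples $(F^*,B,t)$, we obtain
$$\lfloor Z\rfloor\cdot\#\mathcal E\ll p^{n+1}\Bigl(Y^{n+1}+Z\cdot\frac{Y^{n+1}}Z\Bigr)\ll X^{n+1}.$$
Since $Z$ is a fixed positive power of $X$, the proposition follows.
\end{proof}

\subsection{A small resultant makes a form unstable}\label{conclusion}

\begin{proof}[Proof of Theorem~\ref{res}]
By Lemma~\ref{regular}, we may assume that $F$ is regular, again with $Z=X^\gamma$. Suppose that a nonzero form $G$ of degree $d$ violates \eqref{resineq}. Put $g(T)=G(T,1)$ and $Y=XH(G)$, and order the roots so that $|g(\alpha_1)|\leq\dots\leq|g(\alpha_n)|$. Inverting the Vandermonde matrix gives $|g(\alpha_r)|\geq H(G)Z^{-O(1)}$. Hence
$$|\Res(F,G)|=|a_0|^d\prod_{j=1}^n|g(\alpha_j)|\geq Z^{-O(1)}X^dH(G)^{n-1-d}\prod_{j=1}^r|g(\alpha_j)|.$$
It follows that $\prod_{j\leq r}|g(\alpha_j)|\leq Y^{-\epsilon/2}$.

For $j\leq r$, put $b_j=\max(|g(\alpha_j)|,Y^{-n})$. Then $Y^{-n}\leq b_j\leq Y$, and we still have $\prod b_j\leq Y^{-\epsilon/2}$. Let $b$ be the geometric mean of the $b_j$. Put $Q=Y^{n+1}$, and define nondecreasing weights by $b_j=bQ^{c_j}$. Then
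$$|g(\alpha_j)|\leq Q^{c_j-2\delta}\quad(j\leq r),\qquad\text{where }\delta=\frac{\epsilon}{4n(n+1)}.$$
The set of nondecreasing weight vectors is compact. So $c$ lies within $\delta$ of a member of a fixed finite set of such vectors, and for that member $F$ is $\delta$-unstable at $Q\geq X$. We conclude by applying Proposition~\ref{allscales} to each $d$ and to each vector in the finite set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $F(x_0,y_0)=h$ with $x_0,y_0\in\OO_K$ and $d=[K:\Q]\leq n-2$. Then
$$G(x,y)=\prod_{\sigma:K\hookrightarrow\C}\bigl(\sigma(y_0)x-\sigma(x_0)y\bigr)$$
is a nonzero integral form of degree $d$, and
$$|\Res(F,G)|=\prod_\sigma|F(\sigma x_0,\sigma y_0)|=|h|^d.$$
For $X>h^2$, this violates \eqref{resineq} with $\epsilon=1/2$. Theorem~\ref{res} therefore gives \eqref{saving}. By \cite[Theorem~1.2]{AB}, the number of forms of height at most $X$ that represent $h$ everywhere locally is $\gg X^{n+1}$. Hence $100\%$ of these forms have properties (i) and~(ii).
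\end{proof}

\end{document}
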